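\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\re}{Re}

\title{Non-unitary twists and the independence of the zeros of the Selberg zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\textbf{Abstract}. We prove that the nonzero Laplace eigenvalues of almost every closed hyperbolic surface of genus at least three are algebraically independent. In particular, the Selberg zeta function of such a surface satisfies the linear independence hypothesis. The Fenchel--Nielsen twist acts on the Fourier modes of a collar by unitary characters, and the proof makes these characters non-unitary. As an application, we obtain a central limit theorem for closed geodesics with lengths in short intervals.

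\textit{Keywords}: Selberg zeta function, linear independence hypothesis, non-unitary twist, Teichm\"uller space.

\section{Introduction}

Let $X$ be a closed oriented hyperbolic surface of genus $g$. Its Selberg zeta function is given for $\re s>1$ by the product
\[
Z(s)=\prod_{\gamma\ \mathrm{prime}}\ \prod_{k=0}^{\infty}\big(1-e^{-(s+k)l(\gamma)}\big)
\]
over the oriented prime closed geodesics, and it extends to an entire function. Let $0=\lambda_0(X)<\lambda_1(X)\le\lambda_2(X)\le\cdots$ be the eigenvalues of the Laplacian, repeated according to multiplicity, and write $\lambda_j=\frac14+r_j^2$. The non-real zeros of $Z$ are the points $\frac12\pm ir_j$ with $r_j>0$.

Thus $Z$ satisfies the Riemann hypothesis, apart from real zeros. The other standard hypothesis on the zeros of a zeta function is the \emph{linear independence hypothesis}: the positive ordinates, listed with multiplicity, are linearly independent over $\Q$. For Dirichlet $L$-functions it is a conjecture, on which the theory of Rubinstein and Sarnak \cite{RS} rests. In \cite{Ko}, Kowalski proved its analogue for most curves in suitable families over finite fields, where only finitely many zeros are involved. We know of no hyperbolic surface for which it has been established.

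If infinitely many parameters are available, generic properties of the spectrum follow from first order perturbation theory. This is how Uhlenbeck \cite{Uh} obtained simplicity for generic metrics, and how Privat and Sigalotti \cite{PrS} obtained rational independence for generic domains. The Teichm\"uller space $\T_g$ has dimension $6g-6$, while a relation may involve any number of eigenvalues, so these arguments do not apply.

The closest earlier work on finite dimensional families concerns cusp forms. Phillips and Sarnak \cite{PS} conjectured that cusp forms disappear under generic deformations of a surface with cusps. The results of Wolpert \cite{Wo} and Luo \cite{Lu} in this direction assume bounds on the multiplicities in an arithmetic spectrum. In \cite{HJ}, Hillairet and Judge removed such assumptions for hyperbolic triangles, by following analytic eigenvalue branches through a degeneration. We use their strategy, together with Judge's theorem \cite{Ju} that such branches converge.

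We prove the following theorems. The term \emph{almost every} refers to Lebesgue measure in Fenchel--Nielsen coordinates.

\begin{thm}\label{main}
Let $g\ge3$ and let $\mathbb F\subset\C$ be a countable field. For almost every $X\in\T_g$, and for a residual set of $X$, the numbers $\lambda_1(X),\lambda_2(X),\dots$ are algebraically independent over $\mathbb F$.
\end{thm}

The $r_j$, $j\geq1$, are then algebraically independent as well. This gives

\begin{thm}\label{LI}
For $g\ge3$, the Selberg zeta function of almost every $X\in\T_g$ satisfies the linear independence hypothesis.
\end{thm}

For an application, fix a real function $\varphi\in C_c^\infty(\R)$ and put $\hat\varphi(r)=\int\varphi(u)e^{iru}du$. Let
\[
H(r)=\varepsilon\hat\varphi(\varepsilon r)e^{irR}+\varepsilon\hat\varphi(-\varepsilon r)e^{-irR}.
\]
The smoothed number of closed geodesics of length close to $R$, minus its main term, is
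\[
E_\varepsilon(R)=\sum_{\gamma}\frac{l(\gamma_0)}{2\sinh(l(\gamma)/2)}\,\varphi\Big(\frac{l(\gamma)-R}{\varepsilon}\Big)-\sum_{\lambda_j\le1/4}H(r_j).
\]
Here $\gamma$ runs over all oriented closed geodesics and $\gamma_0$ is the underlying prime geodesic.

\begin{thm}\label{CLT}
Let $g\ge3$. For almost every $X\in\T_g$ the following holds for all $\varphi$. If $R$ is uniformly distributed in $[0,R_0]$, then $E_\varepsilon(R)$ has a limit law as $R_0\to\infty$. As $\varepsilon\to0$, this law tends to the centered Gaussian law of variance $4(g-1)\int_0^\infty|\hat\varphi(r)|^2r\,dr$.
\end{thm}

Our method does not cover genus two, and it gives no explicit surface.

The starting point is the treatment of non-unitary twists by M\"uller \cite{Mu} and Spilioti \cite{Sp}. A twisted Laplacian coincides locally with the usual one, and only the transition maps change. If these are not unitary, self-adjointness is lost, but the spectrum remains discrete and is still described by the zeros of a holomorphic function. We apply this principle to the gluing of pairs of pants. A twist $\theta$ along a geodesic of length $\ell$ multiplies the $m$-th Fourier mode by $e^{2\pi im\theta}$, and this mode crosses the collar with an amplitude of size $e^{-2\pi^2|m|/\ell}$. For real parameters the amplitude is hidden by errors that are powers of $\ell$. For complex $\theta$ and almost imaginary $\ell$ it becomes the main term, and perturbation theory can be carried out without any knowledge of multiplicities. This use of complex parameters is akin to that of Thomas \cite{Th}. Almost imaginary lengths are familiar from the work of Kerckhoff and Thurston \cite{KT}.

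In this way we show that, when one geodesic is pinched in a generic manner, all but finitely many branches descend to $\frac14$. The intermediate step is the absence of cusp forms on the limit surface (Proposition \ref{nocusp}). Near $\frac14$ the branches solve an explicit equation in which each zero occurs as a frequency. We use this to pass from distinctness to linear independence, and from linear to algebraic independence.

Section 2 fixes coordinates and treats eigenvalue branches. The twisted gluing operator is defined in section 3, and its limit at the maximal degeneration is analyzed in section 4. Section 5 deals with surfaces with two cusps. The three theorems are proved in section 6.

\section{Preliminaries}

Fix $g\ge3$ and put $N=2g-2\ge4$. We use a pants decomposition whose dual graph is a cycle $v_1,\dots,v_N$ in which the edges $v_1v_2,v_3v_4,\dots,v_{N-1}v_N$ are doubled. Let $e_0$ be the edge $v_Nv_1$. Pinching $e_0$ gives a pants decomposition for $\T_{g-1,2}$, with cusps on $v_1$ and $v_N$. We call these the \emph{original cusps}. We also fix a path $v_1v_2\cdots v_N$ in the graph.

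A short geodesic of length $\ell$ has a collar with coordinates $x\in\R/\Z$ and $\frac34\le y\le b-\frac34$, where $b=\pi/\ell$. The metric is
\begin{equation}\label{collar}
V_\ell(y)(dx^2+dy^2),\qquad V_\ell(y)=\frac{\ell^2}{\sin^2\ell y}.
\end{equation}
For a cusp, $\ell=0$ and $V_0=y^{-2}$. Each of the two adjacent pairs of pants has its own coordinates, with $x=0$ on a seam, and these are related by $(x',y')=(\theta-x,b-y)$. Here $\theta$ is the Fenchel--Nielsen twist divided by $\ell$. The $(\log\ell_e,\theta_e)$ are global real-analytic coordinates on Teichm\"uller space, and the word \emph{line} refers to them.

Choose a set $\E$ of edges and fix the coordinates of the other edges. Let $Y$ be the surface, possibly disconnected, with $\ell_e=0$ for $e\in\E$. Each $e\in\E$ gives two cusps $h,\bar h$ of $Y$, which we also call half-edges. Let $P$ be the compact part of $Y$ obtained by removing $\{y>1\}$ from all cusps. For small $\ell=(\ell_e)_{e\in\E}$, the surface with its necks $\{1<y<b-1\}$ and cusps $\{y>1\}$ removed is isometric to $(P,g_\ell)$. The metrics $g_\ell$ can be chosen of the form \eqref{collar} near $\partial P$, and real-analytic in $\ell$ near $0$ with values in $C^2$. Indeed, the geodesics carrying the seams and the developing map $\frac2\ell\tanh\frac{\ell(x+iy)}2$ of a collar are analytic at $\ell=0$, and one patches with a fixed partition of unity (compare \cite{Sc}). A \emph{ray} is a line $\ell_e=\kappa_et$, $e\in\E$, on which all other coordinates are constant. We follow it as $t\to0$.

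If there are original cusps, we restrict the Dirichlet form to functions whose constant terms vanish for $y\ge1$ in these cusps. The associated operator has compact resolvent \cite{CdV}. The cusp forms are its eigenfunctions whose constant terms have zero derivative at $y=1^-$. Along any line, the eigenvalues and eigenfunctions of this operator, or of the Laplacian in the closed case, form real-analytic \emph{branches} \cite[Chapter VII]{Ka}. The next lemma is standard, see \cite[section 3]{HJ}.

\begin{lem}\label{dich}
On a line in $\T_{g-1,2}$, either only countably many surfaces have a cusp form, or some branch is the eigenvalue of a cusp form at every point. If one surface has no cusp form, then almost every surface has none.
\end{lem}
\begin{proof}
Group the branches that coincide identically. Different groups meet at countably many points. On each group the derivatives of the constant terms form an analytic matrix, which has a kernel either everywhere or on a discrete set. For the second statement, use the lines through the given surface and Fubini's theorem.
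\end{proof}

The following is a version of Judge's theorem \cite{Ju}. We give a proof that allows cusps and several collars.

\begin{lem}\label{judge}
Along a ray, every branch has a finite limit.
\end{lem}
\begin{proof}
Let $\lambda(t)>0$ be a branch with normalized eigenfunction $u$. In the coordinate $\rho=\ell\cot\ell y$ the collar metric is $w^{-1}d\rho^2+w\,dx^2$, where $w=\rho^2+\ell^2$. Outside the regions $|\rho|\le\frac12$ the metric is smooth in $t$ up to $t=0$. The variation formula therefore gives
\begin{equation}\label{had}
\dot\lambda\ge-C\lambda-\frac{2J}t,\qquad J=\sum_{e\in\E}\int_{|\rho|\le1/2}\frac{\ell_e^2}{w^2}|u_x|^2\,d\rho\,dx\le\lambda .
\end{equation}
A Fourier mode $f$ of frequency $\pm k\ne0$ satisfies $-(wf')'+k^2f/w=\lambda f$. Multiply by $\chi^2\bar f/w$, where $\chi$ is a cutoff equal to $1$ on $|\rho|\le\frac12$. Since $w'^2\le4w$, the Cauchy--Schwarz inequality gives $\int\chi^2k^2w^{-2}|f|^2\le(\lambda+C)\int w^{-1}|f|^2$. Hence $J\le Ct^2\lambda(1+\lambda)$, and $\Lambda=(1+\lambda)^{-1}$ satisfies $\dot\Lambda\le C\Lambda+Ct$. If $t^2\lambda\to0$, we integrate from a point with $\Lambda(t_0)\gg t_0^2$ down to $0$ and find that $\lambda$ is bounded. Then $\dot\lambda\ge-C$, so $\lambda$ converges.

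By \eqref{had}, $e^{Ct}t^2\lambda$ has logarithmic derivative at least $2(\lambda-J)/(t\lambda)\ge0$. Suppose that its limit $c$ at $t=0$ is positive. Then $\int_0(\lambda-J)(t\lambda)^{-1}dt<\infty$. We reach a contradiction by proving, mode by mode, that $J\le C\log(1/t)(\lambda-J)$.

Put $\rho=\ell\sinh\varrho$, $\nu=k/\ell$ and $\phi=(\ell\cosh\varrho)^{1/2}f$. Then
\begin{equation}\label{liou}
\phi''=-U\phi,\qquad U=\lambda-\tfrac14-(\nu^2+\tfrac14)\cosh^{-2}\varrho .
\end{equation}
The mode contributes $\int\nu^2\cosh^{-4}\varrho\,|\phi|^2$ to $J$. Up to constants, its contribution $E$ to $\lambda-J$ bounds the part of this integral outside any fixed neighbourhood of $0$, and it bounds $\int_{-2}^2(|\phi'|^2+\nu^2\varrho^2|\phi|^2)$.

The numbers $(t\nu)^2=k^2/\kappa_e^2$ form a fixed discrete set. If $(t\nu)^2\ne c$, then on a fixed interval about $0$ the function $U$ has constant sign and $|U|\ge\nu^2/C$. Multiplying \eqref{liou} by $\chi^2\bar\phi$, with $\chi$ supported there and equal to $1$ near $0$, gives $\nu^2\int\chi^2|\phi|^2\le CE$.

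If $(t\nu)^2=c$, then $\nu^2-C\nu\le\lambda\le C\nu^2$. Adding to $U$ a bump of height $O(\nu)$ and width $O(\nu^{-1/2})$, we obtain $\tilde U$ such that on $[-2,2]$
\[
\tilde U\ge(\nu+\nu^2\varrho^2)/C,\qquad|\tilde U'|\le C\nu\tilde U^{1/2},\qquad|\tilde U''|\le C\nu^2 .
\]
Thus $|U-\tilde U|\tilde U^{-1/2}+|\tilde U^{-1/4}(\tilde U^{-1/4})''|$ has bounded integral. By the Liouville transformation and Gronwall's inequality, the values of $\tilde U^{1/2}|\phi|^2+\tilde U^{-1/2}|\phi'|^2$ on $[-2,2]$ are comparable with one another. Integration over $[1,2]$ shows that they are $O(E/\nu)$. Hence $\nu^2\int_{-2}^2|\phi|^2\le C\nu E\int_{-2}^2\tilde U^{-1/2}\le CE\log\nu$.
\end{proof}

Let $Y_0=\Gamma_0(4)\backslash\mathbb H^2$ be the thrice punctured sphere. Its isometries permute the cusps, and one reflection acts by $x\mapsto-x$ in all three of them. Its only eigenvalue in $[0,\frac14]$ is $0$ \cite{Hu}. Its scattering matrix $\Phi(s)$ has diagonal and off-diagonal entries
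\begin{equation}\label{scat}
\phi(s)\frac{2^{1-2s}}{2^{2s}-1},\qquad\phi(s)\frac{1-2^{1-2s}}{2^{2s}-1},\qquad\text{where }\ \phi(s)=\sqrt\pi\,\frac{\Gamma(s-\frac12)\zeta(2s-1)}{\Gamma(s)\zeta(2s)} .
\end{equation}
In particular $\Phi(\frac12)=-\Id$. For the spectral theory of surfaces with cusps we refer to \cite{Iw}.

\section{The twisted gluing operator}

Write $\lambda=s(1-s)=\frac14+r^2$, with $\lambda$ in a bounded set. On a collar, the $m$-th Fourier coefficient of an eigenfunction solves
\[
-f''+k^2f=\lambda V_\ell f,\qquad k=2\pi|m| .
\]
We now allow $\ell$ to be complex, with $b=\pi/\ell$ large and $-\pi/8<\arg b<5\pi/8$.

For $m\ne0$, consider the Volterra equation
\[
F(y)=1-\lambda\int_y^{\infty e^{-i\pi/4}}\frac{1-e^{-2k(y'-y)}}{2k}V_\ell(y')F(y')\,dy'
\]
on the lines of direction $e^{-i\pi/4}$ that meet $[1,b-1]+b\Z$. Since $|V_\ell(y)|\le C\operatorname{dist}(y,b\Z)^{-2}$, the integral of $|V_\ell|$ over these lines is uniformly bounded. On the lines through $\pm1$ the integral of $|V_\ell-V_0|$ is $O(|\ell|)$, because the integrand is $O(|\ell|^2)$ for $|y|\le|b|/2$ and $O(|y|^{-2})$ elsewhere. Iteration gives a $b$-periodic solution, holomorphic in $(y,\lambda,\ell)$. The numbers $k(F(\pm1)-1)$ and $F'(\pm1)$ are bounded, and they differ from their values at $\ell=0$ by $O(|\ell|)$, uniformly in $m$. Put
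\[
K_m(y)=e^{-k(y-1)}F(y),\qquad I_m(y)=e^{k(y-1)}F(-y).
\]
These functions solve the mode equation, and
\begin{equation}\label{KI}
K_m(b-y)=e^{-k(b-2)}I_m(y).
\end{equation}
For $\ell=0$, $K_m$ is a positive multiple of $\sqrt y\,K_{s-1/2}(ky)$. Letting $y\to i\infty$ shows that the Wronskian $K_mI_m'-K_m'I_m$ then equals $2k$.

For $m=0$ and $s\ne\frac12$, let $I_0$ and $K_0$ be the Frobenius solutions $y^s(1+\cdots)$ and $y^{1-s}(1+\cdots)$, where the dots are power series in $\ell^2y^2$. Write a solution on $(0,b)$ as $p_0I_0+a_0K_0$ at each of the two ends, so that $p_0,a_0\in\C^2$. By scaling,
\begin{equation}\label{S}
p_0=\ell^{2s-1}S(s)a_0,
\end{equation}
with a $2\times2$ matrix $S(s)$ independent of $\ell$, provided that $a_0$ determines the solution. For $\re s=\frac12$, $s\ne\frac12$, this holds and $S(s)$ is unitary, since the Wronskian of a solution with its conjugate is constant. It also holds for $\frac12<s\le1$. Indeed, for $\lambda\le\frac14$ and $\nu=0$ we have $U<0$ in \eqref{liou}, so no nonzero solution has $\bar\phi\phi'\to0$ at both ends. Near all these points $S$ is holomorphic. For $s=1$ the solutions are linear in $y$, and $(S(1)a_0)^h=(a_0^{\bar h}-a_0^h)/\pi$.

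For $u\in H^2(P)$ and a cusp $h$ of $Y$, define $a_m^h$ and $p_m^h$ by requiring that the $m$-th Fourier coefficient of $u$ and $a_m^hK_m+p_m^hI_m$ have the same Cauchy data at $y=1$. We view $a$ and $p$ as elements of $H^{3/2}(\partial P)$, and call $p$ the \emph{principal part} of $u$.

\begin{defi}
Let $z=(q_e,\tilde q_e)_{e\in\E}$ be small and let $\omega=(\omega_e)_{e\in\E}$. For each edge $e=\{h,\bar h\}$, for both orders of $h,\bar h$, and for $m\geq1$, put
\[
(Qa)^h_{-m}=q_e^{\,m}a^{\bar h}_m,\qquad(Qa)^h_{m}=\tilde q_e^{\,m}a^{\bar h}_{-m},\qquad(Qa)_0^h=\omega_e(S(s)a_0)^h .
\]
At the original cusps put $Qa=0$. The \emph{twisted gluing operator} is
\[
T(\lambda,z,\omega;\ell)\colon H^2(P)\to L^2(P)\oplus H^{3/2}(\partial P),\qquad u\mapsto\big((\Delta_{g_\ell}-\lambda)u,\ p-Qa\big).
\]
The elements of its kernel are called \emph{solutions}.
\end{defi}

By \eqref{KI} and \eqref{S}, an eigenfunction on a closed surface, or a cusp form on a surface with two cusps, restricts to a solution for
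\begin{equation}\label{par}
q_e=e^{-2\pi(b_e-2)+2\pi i\theta_e},\qquad\tilde q_e=e^{-2\pi(b_e-2)-2\pi i\theta_e},\qquad\omega_e=\ell_e^{2s-1}.
\end{equation}
The restriction map is injective by unique continuation. For real parameters, $z$ is exponentially small.

The family $T$ is holomorphic for $\ell$ in the above sectors, and
\begin{equation}\label{err}
T(\lambda,z,\omega;\ell)=T(\lambda,z,\omega;0)+O(|\ell|)
\end{equation}
in norm. For $\ell=0$ it is a compact perturbation of the coercive problem with boundary operator $\partial_y+1+|D_x|$, up to an isomorphism on the boundary. So $T$ is Fredholm of index zero.

For $z=0$, $\omega=0$, $\ell=0$, the inverse of $T$ is given by the meromorphically continued resolvent of $Y$. At $\lambda_0\ne\frac14$ with $\lambda_0\geq0$ it has at most a simple pole, whose residue has as its range the $L^2$-eigenspace. If $\lambda_0=\frac14+r_0^2$ with $r_0>0$, we take $s_0=\frac12-ir_0$ and call $\omega$ \emph{non-resonant} if
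\[
\det\big(\Id-\omega S(s_0)\Phi_Y(s_0)\big)\ne0 .
\]
Here $\Phi_Y$ is the scattering matrix of $Y$, and $\omega S$ is extended by zero at the original cusps. By unitarity, $\omega$ is non-resonant if all $|\omega_e|<1$. The polar part of the resolvent consists of cusp forms, so it does not affect $a_0$. We can therefore satisfy the condition on the constant terms by adding Eisenstein series. This gives, for $\lambda$ near $\lambda_0$ and uniformly for $\omega$ in a compact non-resonant set,
\begin{equation}\label{inv}
\|T(\lambda,0,\omega;0)^{-1}\|\le C|\lambda-\lambda_0|^{-1}.
\end{equation}
The inverse is bounded if $\lambda_0$ is not an eigenvalue of $Y$.

\begin{lem}\label{limit}
Let $\lambda(t)\to\lambda_0\ne\frac14$ be a branch along a ray, consisting of eigenvalues of cusp forms if there are original cusps. Then $\lambda_0$ is an $L^2$-eigenvalue of $Y$. Moreover:
\begin{enumerate}
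\item If $\lambda_0<\frac14$, then $\lambda(t)=\lambda_0+O(t^c)$ for some $c>0$. The number of such branches is at most the multiplicity of $\lambda_0$.
\item If $\lambda_0>\frac14$, there are open intervals accumulating at $t=0$ on which $\lambda(t)=\lambda_0+O(t)$ and $\ell^{2s_0-1}$ stays in a compact non-resonant set.
\end{enumerate}
\end{lem}
\begin{proof}
In the first case $\omega=O(t^c)$ on a disc about $\lambda_0$. Apply \eqref{err} and the operator version of Rouch\'e's theorem \cite{GS}.

In the second case $\omega_e=\kappa_e^{-2ir}t^{-2ir}$ with $r=r(t)\to r_0$, and the factor $t^{-2ir}$ winds around the unit circle infinitely often. The function $\det(\Id-\upsilon\kappa^{-2ir_0}S(s_0)\Phi_Y(s_0))$ is a polynomial in $\upsilon$ with constant term $1$, so it has finitely many zeros. Hence $\omega$ stays in a compact non-resonant set on intervals accumulating at $0$. There the assertions follow from \eqref{err} and \eqref{inv}.
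\end{proof}

Near $\lambda=\frac14$ we use the basis $\frac12(I_0+K_0)$, $(I_0-K_0)/(2s-1)$, which is holomorphic in $\lambda$. The coordinates of the constant term in this basis are
\[
\xi=p_0+a_0,\qquad\eta=(s-\tfrac12)(p_0-a_0).
\]
For $\ell=1$, the solutions of the zero mode equation on $(0,\pi)$ are described by $\xi=B(\lambda)\eta$, where $B$ is a $2\times2$ matrix holomorphic near $\frac14$. This follows from the above remark on \eqref{liou}. The matrix $B(\frac14)$ is real and commutes with the exchange of the two ends. Its off-diagonal entry $b_0$ is nonzero, since no nonzero solution has $\xi=\eta=0$ at one end.

Passing from $\ell=1$ to $\ell=e^{-L}$ replaces $(\xi,\eta)$ in this relation by $(\xi\cos rL+\eta r^{-1}\sin rL,\ \eta\cos rL-\xi r\sin rL)$. So the gluing condition on an edge reads
\begin{equation}\label{edge}
\cos(rL)\,(\xi-B\eta)+\frac{\sin rL}{r}\,(\eta+r^2B\xi)=0 .
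\end{equation}
For $\ell=\kappa e^{-L}$ we can keep $L$ and replace $B$ by a matrix whose value at $\frac14$ is $B(\frac14)+\log\kappa$.

We call $Y$ \emph{regular} if $\Delta u=\frac14u$ has no nonzero solution on $P$ with $\eta=0$ and $p_m=0$ for all $m\neq0$. In that case, for $\lambda$ near $\frac14$ and small real $\ell$, the functions with $\Delta u=\lambda u$ that satisfy the gluing conditions for $m\ne0$ are parametrized by $\eta$, and
\begin{equation}\label{A}
\xi=\big(A_Y(\lambda)+O(|\ell|)\big)\eta .
\end{equation}
Both terms are holomorphic in a fixed disc about $\frac14$.

The surface $Y_0$ is regular. Indeed, its Eisenstein series vanish at $s=\frac12$, and their $s$-derivatives realize every $\eta$. By Green's formula, a solution with $\eta=0$ has $\xi=0$, so it is a cusp form and hence zero. From \eqref{scat} we get $A_{Y_0}(\frac14)=\frac12\Phi'(\frac12)$. This matrix has equal diagonal entries, and its off-diagonal entries are $-\log2$.

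\section{The limit operator}

In sections 4 and 5 we work in $\T_{g-1,2}$ and pinch all edges, so that $Y$ consists of $N$ copies of $Y_0$. Fix an eigenvalue $\lambda_0>\frac14$ of $Y_0$, with eigenspace $\mathcal V$, and a small disc $\mathbb D$ about $\lambda_0$. A solution is \emph{cuspidal} if $a_0=0$ at both original cusps.

\begin{prop}\label{model}
There are arbitrarily small $z$ for which $T(\lambda,z,0;0)$ has no nonzero cuspidal solution with $\lambda\in\mathbb D$.
\end{prop}

Throughout this section $\ell=0$ and $\omega=0$, so $p_0=0$. The sequences $a,p$ are now indexed by $m\ne0$, and $\mathbf e_m$ denotes the standard basis at a cusp. Let $G(\lambda)$ send $p$ to the sequence $a$ of the function with $\Delta u=\lambda u$ and principal part $p$. By Green's formula, $G$ is symmetric for the bilinear pairing
\[
\langle p,a\rangle=\sum_h\sum_{m\ne0}4\pi|m|\,p^h_{-m}a^h_m .
\]
So is $Q$. Green's formula against a cusp form also gives, on each copy of $Y_0$,
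\begin{equation}\label{pole}
G(\lambda)=\frac1{\lambda_0-\lambda}\sum_f a(f)\,\langle\,\cdot\,,a(\bar f)\rangle+G_{\rm reg}(\lambda).
\end{equation}
Here $f$ runs over an orthonormal basis of $\mathcal V$, and $G_{\rm reg}$ is holomorphic in $\mathbb D$. The function
\[
D(\lambda,z)=(\lambda-\lambda_0)^{N\dim\mathcal V}\det(\Id-QG(\lambda))
\]
is holomorphic, and by \cite{GS} its zeros are the eigenvalues of the family $T$, with algebraic multiplicity. We call them \emph{roots}.

For indices at one cusp, put $G_{mm'}=\langle\mathbf e_{-m},G\mathbf e_{-m'}\rangle$. By the reflection, $G_{mm'}=G_{-m,-m'}$. Let $C_m$ be the coefficient $a_0$ produced by the principal part $\mathbf e_{-m}$ at another cusp of the same copy of $Y_0$.

\begin{lem}\label{kloo}
For $m\ne0$, the functions $G_{mm}$ and $C_m$ do not vanish identically.
\end{lem}
\begin{proof}
Both are meromorphic in $s\in\C\setminus\{\frac12\}$. For $\re s>1$, the function with principal part $\mathbf e_{-m}$ is a multiple of Niebur's Poincar\'e series. By its Fourier expansion (\cite{Ni}, \cite[Chapter 5]{Iw}), $G_{mm}$ and $C_m$ are nonzero multiples of
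\[
\sum_{4\mid c}\frac{\Kl(-m,m;c)}c\,I_{2s-1}\Big(\frac{4\pi|m|}c\Big)\qquad\text{and}\qquad\sum_{c\ \mathrm{odd}}\frac{\Kl(m,0;c)}{c^{2s}},
\]
where $\Kl$ is the Kloosterman sum and $I_{2s-1}$ is the Bessel function. As $s\to+\infty$ the first terms dominate, since $\Kl(-m,m;4)=2$ and $\Kl(m,0;1)=1$.
\end{proof}

Let $\Xi$ be the countable set of $\lambda\in\mathbb D\setminus\{\lambda_0\}$ at which one of these functions vanishes. For $\lambda\in\Xi$ we have $D(\lambda,0)\ne0$. So on any linear subspace of parameters, no root lies in $\Xi$ for generic small $z$.

\begin{lem}\label{uc}
If a solution has $a_m=p_m=0$ for all $m\neq0$ at some cusp, then it vanishes on the copy of $Y_0$ containing that cusp.
\end{lem}
\begin{proof}
Its lift equals $a_0y^{1-s}$, by analytic continuation. This function is invariant under $\Gamma_0(4)$ only if $a_0=0$.
\end{proof}

We need a formula for the effect of attaching one more vertex. Suppose that some vertices are joined by edges with fixed parameters, and let $G'=(\Id-GQ)^{-1}G$ be the corresponding symmetric operator. Suppose that near a root $\lambda_*\ne\lambda_0$
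\begin{equation}\label{pole2}
G'(\lambda)=\frac1{\lambda_*-\lambda}\sum_i\beta_i\,a(u_i)\langle\,\cdot\,,a(u_i)\rangle+G'_{\rm reg}(\lambda),\qquad\beta_i\ne0,
\end{equation}
where the $u_i$ are solutions. This holds at a simple root, because the residue is symmetric of rank one. Attach a new vertex at a free cusp by an edge with small parameters $z'=(q,\tilde q)$ and gluing map $Q'$. The new vertex returns the principal part $Q'GQ'a$. Solving for the regular part, we find that the roots near $\lambda_*$ are the zeros of $\det(\lambda_*-\lambda-\mathcal H)$, where
\begin{equation}\label{schur}
\mathcal H_{ij}=\beta_i\big\langle Q'a(u_i),\ \big(G(\lambda)+O(|z'|^2)\big)Q'a(u_j)\big\rangle .
\end{equation}
A solution at such a root $\lambda\ne\lambda_*$ has principal part $(\Id+O(|z'|^2))Q'a(u)$ on the new vertex, with $u\ne0$ in the span of the $u_i$.

\begin{proof}[Proof of Proposition \ref{model}]
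Suppose the contrary. The set of $(\lambda,z)$ with a nonzero cuspidal solution is analytic, lies in $\{D=0\}$, and projects onto a neighbourhood of $z=0$. So $D$ has an irreducible Weierstrass factor $\mathcal P(\lambda,z)$ at $(\lambda_0,0)$, all of whose roots carry nonzero cuspidal solutions.

\emph{Step 1: pairs.} Put $q=\tilde q=\tau_i^2$ on the edge $v_{2i-1}v_{2i}$ of the path, and $z=0$ on all other edges. Then $D=\prod_iD_1(\lambda,\tau_i)$. An irreducible factor of the restriction of $\mathcal P$ divides $D_1(\lambda,\tau_i)$ for some $i$. We set the other $\tau$'s to zero. Then for every small $\tau=\tau_i>0$, some root of $\mathcal P$ is a root of $D_1(\cdot,\tau)$. Since $N\ge4$, we may reverse the path if necessary and assume $2i\le N-2$.

The problem for the pair commutes with the exchange of the two vertices and with the reflection. Consider the sector in which these act by signs $\sigma$ and $\epsilon$. There $Q=\sigma\epsilon\Theta^2$, where $\Theta=\operatorname{diag}(\tau^{|m|})$ acts at the glued cusp. A nonzero cusp form of parity $\epsilon$ has a nonzero coefficient $a_m$ with $m>0$. So the part of $\mathcal V$ of parity $\epsilon$ has an orthonormal basis $f_1,\dots,f_d$ whose first nonzero coefficients occur at indices $0<m_1<\dots<m_d$. By \eqref{pole}, the roots in this sector are the zeros of $\det(\lambda_0-\lambda-\mathcal H)$, where
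\[
\mathcal H_{jl}=\sigma\epsilon\big\langle\Theta(\Id+O(\tau^2))\Theta a(f_l),\,a(\bar f_j)\big\rangle=\sigma\epsilon\,\tau^{m_j+m_l}\big(c_j\delta_{jl}+O(\tau)\big)
\]
and $c_j=8\pi m_j|a_{m_j}(f_j)|^2>0$. The $j$-th elementary symmetric function of $\mathcal H$ is
\[
(\sigma\epsilon)^jc_1\cdots c_j\,\tau^{2(m_1+\dots+m_j)}(1+O(\tau)),
\]
uniformly in $\lambda$. By Rouch\'e's theorem, the roots in the sector are simple and satisfy
\[
\lambda_0-\lambda=\sigma\epsilon\,c_j\tau^{2m_j}(1+o(1)),\qquad j=1,\dots,d .
\]
For fixed $\epsilon$, the two values of $\sigma$ give different roots. Hence every root of $D_1(\cdot,\tau)$ differs from $\lambda_0$, and it is either simple, or double with one even solution $u_1$ and one odd solution $u_2$. In the second case \eqref{pole2} holds, as one sees in each sector separately. Fix a generic small $\tau$ and a root $\lambda_*\notin\Xi$ of $\mathcal P$ of this kind.

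\emph{Step 2: splitting a double root.} Attach $v_{2i+1}$ along the path, with parameters $(q,\tilde q)$. Let $m\geq1$ be the least index for which $a_m(u_1)$ or $a_m(u_2)$ is nonzero at the cusp used. It exists by Lemma \ref{uc}. Put $\gamma_j=\beta_ja_m(u_j)^2$ and
\[
W=G_{mm}(q^{2m}+\tilde q^{2m}),\qquad W'=2G_{m,-m}\,q^m\tilde q^m,
\]
with $G$ evaluated at $\lambda_*$. By \eqref{schur}, the part of $\mathcal H$ of lowest degree in $(q,\tilde q)$ has degree $2m$, and its discriminant is
\[
\big(\gamma_1(W+W')-\gamma_2(W-W')\big)^2+4\gamma_1\gamma_2G_{mm}^2(q^{2m}-\tilde q^{2m})^2 .
\]
For $\tilde q=0$ this equals $(\gamma_1+\gamma_2)^2G_{mm}^2q^{4m}$. If $\gamma_1+\gamma_2=0$, it equals $16\gamma_1^2G_{mm}^2(q\tilde q)^{2m}$. So it is not the zero polynomial. By Rouch\'e's theorem, the two roots near $\lambda_*$ are simple for $(q,\tilde q)$ in an open set with $0$ in its closure. If $\lambda_*$ is already simple, any small $(q,\tilde q)$ will do.

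\emph{Step 3: reaching the cusp.} Attach $v_{2i+2},\dots,v_{N-1}$, if there are any, with still smaller generic parameters along the path. We obtain a simple root $\lambda_{**}\notin\Xi$ of $\mathcal P$, close to $\lambda_*$, with a solution $u$. All parameters on the edges used are nonzero. So if $u$ vanished on one of $v_{2i-1},\dots,v_{N-1}$, Lemma \ref{uc} would make it vanish on all of them. By the same lemma, $u$ has a coefficient $a_m\ne0$ at the cusp of $v_{N-1}$ that leads to $v_N$. Choose $|m|$ minimal. We assume $m>0$, since otherwise we exchange $q$ and $\tilde q$ below.

Attach $v_N$ with parameters $(q,0)$, $q\ne0$. By \eqref{schur} the root remains simple and moves by $-\beta a_m^2G_{mm}q^{2m}(1+o(1))\ne0$. By continuity it is still a root of $\mathcal P$. Its solution has principal part $q^m(a_m\mathbf e_{-m}+o(1))$ on $v_N$. Hence at the original cusp of $v_N$
\[
a_0=q^m\big(a_mC_m(\lambda_{**})+o(1)\big)\ne0 .
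\]
This contradicts the choice of $\mathcal P$.
\end{proof}

\section{Surfaces with two cusps}

We first transfer Proposition \ref{model} to real surfaces. For real $\ell$ put $t=\max\ell_e$.

\begin{prop}\label{transport}
Let $\lambda_0>\frac14$ be an eigenvalue of $Y_0$, let $n\geq1$, and let $\mathcal K$ be a compact non-resonant set. There is $t_0>0$ such that the surfaces with the following properties form a null set: $t<t_0$, $\min\ell_e\ge t/n$, $\ell^{2s_0-1}\in\mathcal K$, and there is a cusp form with $|\lambda-\lambda_0|\le t^{1/2}$.
\end{prop}
\begin{proof}
Let $\mathcal Z$ be the set of $(\lambda,z,\omega)$ for which $T(\lambda,z,\omega;0)$ has a nonzero cuspidal solution. Here $\lambda$ is near $\lambda_0$, $z$ is small, and all $|\omega_e|<e^{-\pi r_0/2}$. By \eqref{inv}, the projection of $\mathcal Z$ to $(z,\omega)$ is a proper map. Its image is analytic by Remmert's theorem, and it is not the whole domain, by Proposition \ref{model}.

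Choose a point on the torus $|\omega_e|=e^{-\pi r_0}$. Near this point and $z=0$, the image lies in the zero set of a holomorphic function $\mathcal R\not\equiv0$. Let $M$ be the lowest degree in $z$ that occurs in $\mathcal R$. The part of degree $M$ is nonzero at some $(\zeta,\omega^1)$, with $\omega^1$ on the torus and all coordinates of $\zeta$ nonzero. Thus $|\mathcal R(\tau\zeta,\omega)|\ge\tau^M/C$ for small $\tau>0$ and $\omega$ near $\omega^1$.

By a Lyapunov--Schmidt reduction, the existence of a nonzero cuspidal solution is locally equivalent to the vanishing of finitely many holomorphic minors. By \eqref{err}, these differ from their values at $\ell=0$ by $O(|\ell|)$. The {\L}ojasiewicz inequality shows that a point $(\lambda,z,\omega)$ with a nonzero cuspidal solution for the parameter $\ell$ is at distance $O(|\ell|^c)$ from $\mathcal Z$, for some $c>0$. Fix $0<\alpha<\min(\frac12,c/(M+1))$. Then, for small $t$,
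\begin{equation}\label{target}
\text{there is no such solution if }\ z=t^\alpha\zeta,\quad|\ell|=O(t),\quad(\lambda,\omega)\text{ is near }(\lambda_0,\omega^1).
\end{equation}

Now fix a real $\ell^*$ as in the statement, and put $L=\log(1/t)$. Choose $\kappa_e'\in[1,e^{\pi/r_0}]$ with $(\kappa_e't)^{-2ir_0}e^{-\pi r_0}=\omega_e^1$. The first two equations of \eqref{par} with $z=t^\alpha\zeta$ have a solution $(\ell^1,\theta^1)$ such that
\[
\pi/\ell_e^1=i\pi/(\kappa_e't)+O(L),\qquad\re(\pi/\ell_e^1)=\alpha L/2\pi+O(1).
\]
For this solution $(\ell^1)^{2s_0-1}=\omega^1+o(1)$.

We join $(\ell^*,0)$ to $(\ell^1,\theta^1)$ as follows. First rotate all $\ell_e$ simultaneously to the argument $-\pi/4$. Then adjust their moduli to those of $\ell^1$. Then rotate on to $\ell^1$. Finally move $\theta$ from $0$ to $\theta^1$ along a segment. On this path $|\ell_e|\asymp t$ and $z=O(t^\alpha)$. Moreover $|\ell_e^{2s_0-1}|=e^{2r_0\arg\ell_e}$, so $\ell^{2s_0-1}$ stays in a fixed compact non-resonant set. Let $\Omega$ be a connected complex neighbourhood of the path and of $\{\ell^*\}\times\R^{\E}$ on which the same bounds hold, with a slightly larger compact set.

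Consider $T$ with the parameters \eqref{par}, for $(\ell,\theta)\in\Omega$ and $|\lambda-\lambda_0|<L^{-2}$. There $\omega=\ell^{2s_0-1}(1+O(1/L))$. By \eqref{err} and \eqref{inv}, nonzero solutions exist only for $|\lambda-\lambda_0|=O(t^\alpha)$. So the analytic set of points with a nonzero cuspidal solution projects properly to $\Omega$, and its image is analytic. By \eqref{target}, the image misses $(\ell^1,\theta^1)$. Hence its real points form a null set. Countably many domains $\Omega$ cover all the surfaces in the statement.
\end{proof}

The branches that tend to $0$ or $\frac14$ are governed by two real symmetric matrices. The first is the graph Laplacian
\[
(\mathsf L\psi)_v=\sum_{e=vv'}\kappa_e(\psi_v-\psi_{v'}).
\]
The second acts on the half-edges other than the original cusps:
\[
\mathsf N=\bigoplus_e\big(B(\tfrac14)+\log\kappa_e\big)-A_Y(\tfrac14).
\]
Its off-diagonal entries are $b_0$ for the two halves of an edge, $\log2$ for two half-edges at one vertex, and $0$ otherwise.

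\begin{lem}\label{graph}
For almost every $\kappa$, no eigenvector of $\mathsf L$ vanishes at $v_N$, and no eigenvector of $\mathsf N$ has zero sum over the half-edges at $v_N$.
\end{lem}
\begin{proof}
It is enough that the indicator vector of $v_N$, respectively of its half-edges, be cyclic. This is the non-vanishing of a polynomial in $\kappa$, respectively in $\log\kappa$, so one example suffices. For $\mathsf L$, take $\kappa=1$ on the path and $\kappa=0$ elsewhere. The matrix is then tridiagonal with nonzero off-diagonal entries.

For $\mathsf N$, take the numbers $\log\kappa_e$ far apart. Fix $e$, and divide the rows of the eigenvalue equation that belong to $e'\ne e$ by $\log\kappa_{e'}-\log\kappa_e$. Let $w_{e'}$ be the reciprocals of these differences. Since $b_0\ne0$, the implicit function theorem gives two simple eigenvalues whose eigenvectors are holomorphic in $w$ near $0$. At $w=0$ they equal $(1,\pm1)$ on $e$ and $0$ elsewhere. As $e$ varies we obtain all eigenvectors.

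It remains to see that the sum at $v_N$ is not identically zero in $w$. If $e$ meets $v_N$, it is $\pm1$ at $w=0$. Otherwise choose a shortest path from $e$ to $v_N$, and let $w$ be nonzero exactly on its edges. The eigenvector is then supported on the half-edges of $e$ and of this path, where the equation is tridiagonal with nonzero off-diagonal entries. So its last entry, which is the sum in question, is nonzero.
\end{proof}

\begin{prop}\label{nocusp}
Almost every surface in $\T_{g-1,2}$ has no cusp forms.
\end{prop}
\begin{proof}
Apply Proposition \ref{transport} to all $\lambda_0$, all $n$, and an exhaustion of the non-resonant points by compact sets. By Fubini's theorem there is a ray that meets each of these countably many null sets in a null set of $t$, and whose $\kappa$ satisfies Lemma \ref{graph}. By Lemma \ref{dich}, it suffices to show that this ray carries no branch $\lambda(t)$ of cusp forms. Such a branch has a limit $\lambda_0$ by Lemma \ref{judge}. By Lemma \ref{limit} and the choice of the ray, $\lambda_0$ is $0$ or $\frac14$.

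Suppose $\lambda_0=0$. Normalize the cusp forms $u$ in $H^2(P)$. By the Fredholm property, a subsequence converges to a nonzero solution of the limit problem. This solution is a constant $\psi_v$ on each component $P_v$ of $P$, and $\psi_{v_N}=0$. Green's formula gives
\[
\lambda\int_{P_v}u=-\sum_{h\text{ at }v}\big(sp_0^h+(1-s)a_0^h\big)+O(t^2).
\]
We insert $1-s=\lambda/s$, the limiting area $2\pi-3$ of $P_v$, and \eqref{S} with the value of $S(1)$. The result is
\[
\lambda\,(2\pi\psi_v+o(1))=\pi^{-1}t^{2s-1}\big((\mathsf L\psi)_v+o(1)\big).
\]
Hence $\psi$ is an eigenvector of $\mathsf L$, contrary to Lemma \ref{graph}.

Suppose $\lambda_0=\frac14$. We have $\xi=\eta=0$ at the original cusps, and we normalize $|\eta|=1$. By \eqref{edge} with $L=\log(1/t)$ and by \eqref{A}, the number $\tan(rL)/r$ is bounded, and a subsequence of the vectors $\eta$ converges to an eigenvector of $\mathsf N$. At the original cusp of $v_N$, \eqref{A} gives $0=\xi=-\log2\sum_{h\text{ at }v_N}\eta^h+o(1)$. This again contradicts Lemma \ref{graph}.
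\end{proof}

\section{Independence of the zeros}

Let $\mathcal U\subset\T_{g-1,2}$ be the connected open set on which all $\ell_e$ are less than a small constant. We will pinch only $e_0$ in a closed surface, with a generic limit $Y\in\mathcal U$. First we describe the matrix $A_Y$.

Write $\ell_e=e^{-L_e}$ and $w_e=r\cot rL_e$ for the edges of $Y$. For $|r|\le1/\max L_e$, equation \eqref{edge} reads
\[
\eta+r^2B\xi+w_e(\xi-B\eta)=0,
\]
and the $w_e$ are small. Together with \eqref{A} for $N$ copies of $Y_0$, this determines $\eta$ on all half-edges from its values at the two cusps of $Y$. Hence $Y$ is regular, and
\begin{equation}\label{AY}
A_Y(\lambda)=\mathcal A(\lambda,w)+O(\max\ell_e),
\end{equation}
where $\mathcal A$ is holomorphic near $(\frac14,0)$ and independent of $Y$. At $\lambda=\frac14$ we have $\eta=-w_e\xi+O(w^2)$ on the edge $e$. So, for some constant $c_0$,
\[
\mathcal A(\tfrac14,w)=c_0\Id-(\log2)^2\operatorname{diag}\Big(\sum_{e\ni v_1}w_e,\ \sum_{e\ni v_N}w_e\Big)+O(w^2).
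\]

Let $\mu_\pm(\lambda,w)$ be the eigenvalues of $(\Id+r^2B\mathcal A)^{-1}(B-\mathcal A)$. At $(\frac14,0)$ they differ by $2b_0\ne0$, and the eigenvectors are $(1,\pm1)$. We put $w_e=w_1$ on the edge $v_1v_2$ of the path and $w_e=w_2$ on all other edges. Then at $(\frac14,0)$
\begin{equation}\label{der}
\partial_{w_1}\mu_\pm=\tfrac12(\log2)^2,\qquad\partial_{w_2}\mu_\pm=\tfrac32(\log2)^2 .
\end{equation}

Similarly, let $\mu_\pm^Y(\lambda)$ be the eigenvalues of $(\Id+r^2BA_Y)^{-1}(B-A_Y)$. They are distinct and holomorphic near $\frac14$. For $j\ge1$, let $r^Y_{j,\pm}(\delta)$ be the holomorphic germ at $\delta=0$ that solves
\begin{equation}\label{sec}
r=\delta\Big(\pi j+\arctan\big(r\,\mu^Y_\pm(\tfrac14+r^2)\big)\Big).
\end{equation}
Let $r_{j,\pm}(\delta;L_1,L_2)$ be the germ defined by the same equation, with $\mu_\pm(\frac14+r^2,r\cot rL_1,r\cot rL_2)$ in place of $\mu_\pm^Y$. Its Taylor coefficients in $\delta$ are holomorphic functions of $(1/L_1,1/L_2)$ near $0$, multiplied by powers of $L_1$ and $L_2$.

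\begin{lem}\label{boot}
The germs $r_{j,\pm}$ satisfy no nontrivial polynomial relation whose coefficients are holomorphic functions of $(1/L_1,1/L_2)$ near $0$.
\end{lem}
\begin{proof}
We use the following fact. A finite nonempty sum
\begin{equation}\label{expsum}
\sum_\nu c_\nu\Lambda^{-n_\nu}e^{-\sigma_\nu\Lambda}(1+o(1)),\qquad c_\nu\ne0,\quad n_\nu\in\Z,
\end{equation}
with distinct $\sigma_\nu\in\C$, cannot vanish for all large $\Lambda$. Indeed, after division by their common size, the largest terms form a nonzero exponential sum with distinct real frequencies, and such a sum does not tend to zero.

Suppose that $\mathcal P$ is a relation among finitely many germs, which we denote by $r_a$. Put $L_1=i\Lambda_1$ and $L_2=i\Lambda_2$, with $\Lambda_1,\Lambda_2\in[\Lambda_0,\infty]$ and $\Lambda_0$ large. Then $w_l=-ir\coth r\Lambda_l$ for $l=1,2$. In the sector $|\arg r|\le\pi/4$, both $w_l$ and $r\partial_rw_l$ are $O(|r|+1/\Lambda_0)$. So for $0<\delta\le\delta_0$, with $\delta_0$ independent of $\Lambda_1,\Lambda_2$, the right side of the equation for $r_a$ is a contraction of the disc $|r-\pi j\delta|\le\delta$. Its fixed point is analytic in $\delta$ and continues the germ. Hence the relation holds on the whole interval $(0,\delta_0]$.

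Fix a small $\delta$. Let $\Lambda_l\to\infty$ while the other parameter is fixed, possibly at $\infty$, and let $r_a^\infty$ be the limit of $r_a$. We have $\re r_a^\infty>0$ and $\coth r\Lambda=1+2e^{-2r\Lambda}+\cdots$. By \eqref{der} and the implicit function theorem,
\begin{equation}\label{asy}
r_a-r_a^\infty=c_a\,e^{-2r_a^\infty\Lambda_l}(1+o(1)),\qquad c_a\ne0 .
\end{equation}

For $\Lambda_1=\Lambda_2=\infty$ the numbers $r_{j,\pm}=\pi j\delta\,(1+\delta\mu_\pm(\frac14,0)+o(\delta))$ are distinct.

Next let $\Lambda_1=\infty$. Suppose that a nontrivial rational combination of the $r_a$ vanished for all $\Lambda_2$. The same combination of the $r_a-r_a^\infty$ would then vanish, contrary to \eqref{asy} and \eqref{expsum}. The $r_a$ are analytic in $\Lambda_2$. So they are linearly independent over $\Q$ for all $\Lambda_2$ outside a countable set.

Finally, fix such a $\Lambda_2$ for which $\mathcal P$ remains nontrivial, and let $\Lambda_1\to\infty$. Expand $\mathcal P$ in monomials $\prod_a(r_a-r_a^\infty)^{n_a}$. The coefficients are holomorphic in $1/\Lambda_1$, and not all of them are zero. By linear independence, the exponents $2\sum_an_ar_a^\infty$ are distinct. So \eqref{asy} turns the relation into a vanishing sum of the form \eqref{expsum}, which is impossible.
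\end{proof}

\begin{prop}\label{good}
Almost every $Y\in\mathcal U$ has the following properties.
\begin{enumerate}
\item The germs $r^Y_{j,\pm}(\delta)$, $j\geq1$, are algebraically independent over $\C$.
\item The $L^2$-eigenvalues of $Y$ are $0$ and $N-1$ numbers in $(0,\frac14)$. These $N-1$ numbers are algebraically independent over $\mathbb F$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix finitely many monomials in the germs, and form the matrix of their Taylor coefficients in $\delta$. By Lemma \ref{boot}, the matrix for the germs $r_{j,\pm}$ has a maximal minor that is a nonzero meromorphic germ in $(1/L_1,1/L_2)$. For a generic real ratio $L_2/L_1\geq1$, this minor is at least $L_1^{-M}$ in absolute value as $L_1\to\infty$, for some $M$.

Give the edge $v_1v_2$ of the path the length $e^{-L_1}$, and all other edges the length $e^{-L_2}$. By \eqref{AY} and Cauchy's estimates on the disc $|r|\le1/L_2$, the corresponding minor for $r^Y_{j,\pm}$ differs from the first one by $O(e^{-L_1/2})$. So it is nonzero for some $Y\in\mathcal U$. It is real-analytic in $Y$, because the boundary problem defining $A_Y$ is invertible and depends analytically on $Y$. Hence it is nonzero almost everywhere. There are countably many sets of monomials, so the first assertion follows.

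By \cite{OR}, $Y$ has at most $N$ eigenvalues in $[0,\frac14]$. By \cite{DPRS} and \cite{Bu}, it has $N$ eigenvalues near $0$. Moreover, the $i$-th nonzero one is comparable with the least total length of pants curves that cut $Y$ into $i+1$ pieces. Give the edges of the path the lengths $t^{\rho_1},\dots,t^{\rho_{N-1}}$, with positive $\rho_i$ that are linearly independent over $\Q$,  and make the other edges shorter still. The nonzero small eigenvalues are then comparable with the $t^{\rho_i}$. So in every nonzero polynomial in them, one monomial dominates as $t\to0$.

Given a nonzero polynomial over $\mathbb F$, take its product over all orderings of these eigenvalues. The product is a real-analytic function on $\mathcal U$, and we have just seen that it is not identically zero. Hence it is nonzero almost everywhere. The remaining $L^2$-eigenfunctions would be cusp forms, and Proposition \ref{nocusp} excludes them.
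\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{LI}]
Fix $Y$ as in Proposition \ref{good}. Consider the ray in $\T_g$ on which $\ell_{e_0}=t$, $\theta_{e_0}=0$, and the other coordinates are those of $Y$. Put $\delta=1/L=1/\log(1/t)$. By Lemmas \ref{judge} and \ref{limit}, every branch tends to $\frac14$ or to an eigenvalue of $Y$. These eigenvalues are simple. So each is the limit of at most one branch, with error $O(t^c)$, and the limit $0$ is taken by the zero branch.

Let a branch tend to $\frac14$. By \eqref{edge} and \eqref{A},
\[
\frac{\tan rL}{r}=\mu^Y_\pm(\lambda)+O(t),
\]
where the error is holomorphic in a fixed disc about $\frac14$. The left side would be unbounded if $r$ were imaginary or if $rL\to0$. By continuity, for small $t$ we therefore have $r>0$ and $rL=\pi j+o(1)$, with a fixed $j\geq1$ and a fixed sign. For each label $(j,\pm)$ the equation has a single solution, and $\eta$ is determined up to a scalar. So different branches have different labels. Comparison with \eqref{sec} gives $r=r^Y_{j,\pm}(\delta)+O(t)$.

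Suppose that finitely many nonzero branches satisfy a polynomial relation over $\mathbb F$ for all $t$. Replace each branch by the corresponding eigenvalue of $Y$, or by $\frac14+r^Y_{j,\pm}(\delta)^2$. We obtain a holomorphic germ in $\delta$ that is $O(e^{-c/\delta})$ as $\delta\to0^+$, and hence zero. Regard it as a polynomial in the variables $\frac14+(r^Y_{j,\pm})^2$. By Proposition \ref{good}(1), all its coefficients vanish. These coefficients are polynomials over $\mathbb F$ in the nonzero eigenvalues of $Y$. By Proposition \ref{good}(2), the relation is trivial.

So each of the countably many nontrivial relations holds only for a countable set of $t$. Hence there is a surface $X^*\in\T_g$ whose nonzero eigenvalues, listed with multiplicity, are algebraically independent over $\mathbb F$.

On every line through $X^*$, each nontrivial relation among the nonzero branches fails at $X^*$, so it holds only on a countable set. Thus, for each nonzero polynomial $\mathcal P$ over $\mathbb F$, the closed set
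\[
\{X\in\T_g:\ \mathcal P(\lambda_1(X),\dots,\lambda_k(X))=0\}
\]
is null by Fubini's theorem, and therefore nowhere dense. This proves Theorem \ref{main}. Since $\lambda_j=\frac14+r_j^2$, the $r_j$ with $j\ge1$ are algebraically independent too, and Theorem \ref{LI} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CLT}]
Let $X$ satisfy the linear independence hypothesis. Apply the Selberg trace formula to the even test function $\varphi((u-R)/\varepsilon)+\varphi((-u-R)/\varepsilon)$, whose Fourier transform is $H$. The contribution of the identity tends to $0$ as $R\to\infty$, by the Riemann--Lebesgue lemma. Hence
\[
E_\varepsilon(R)=\sum_{r_j>0}2\re\big(\varepsilon\hat\varphi(\varepsilon r_j)e^{ir_jR}\big)+o(1),
\]
and the series converges absolutely. By the Kronecker--Weyl theorem, the limit law exists and is that of
\[
\sum_{r_j>0}2\varepsilon|\hat\varphi(\varepsilon r_j)|\cos\vartheta_j ,
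\]
where the $\vartheta_j$ are independent and uniformly distributed angles. Each term is $O(\varepsilon)$. By Weyl's law, $\#\{j:0<r_j\le r\}\sim(g-1)r^2$, so the variance $\sum_j2\varepsilon^2|\hat\varphi(\varepsilon r_j)|^2$ tends to $4(g-1)\int_0^\infty|\hat\varphi(r)|^2r\,dr$. Lindeberg's theorem completes the proof. The same use of independent frequencies appears in \cite{HR}, for lattice points in thin annuli.
\end{proof}

\end{document}
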